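\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\gG}{\mathsf G}\newcommand{\gB}{\mathsf B}\newcommand{\gT}{\mathsf T}
\newcommand{\gU}{\mathsf U}\newcommand{\gM}{\mathsf M}\newcommand{\gH}{\mathsf H}
\newcommand{\gF}{\mathsf F}\newcommand{\gS}{\mathsf S}\newcommand{\bT}{\mathbf T}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\ft}{\mathfrak t}
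\newcommand{\fu}{\mathfrak u}\newcommand{\fv}{\mathfrak v}
\newcommand{\cX}{\mathcal X}\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\GK}{{\mathcal G_K}}\newcommand{\rhobar}{{\overline\rho}}
\newcommand{\PG}{(\varphi,\Gamma)}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\unr}{unr}

\begin{document}

\title{The infinite fern for $L$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that crystalline parameters are Zariski dense among the $p$-adic $L$-parameters of any connected reductive group over a $p$-adic field, for every $p$. For ramified groups, crystallinity is replaced by its natural analogue. We also prove the conjecture of Conti, Moakher and Quast on the closure of the crystalline points, for all reductive groups, connected or not. For odd unitary groups, the leaves of the infinite fern fail to span the tangent space at every generic point. We obtain the missing direction from a transcendence theorem for Bloch--Kato logarithms.
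\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a finite extension $K/\Q_p$ with absolute Galois group $\GK$. Crystalline representations of given Hodge--Tate weights fill a small part of a deformation space of $\GK$. When the weights vary, they are expected to become Zariski dense. Such a density theorem lets one prove an identity for all Galois representations by checking it where $p$-adic Hodge theory applies. This is how it enters the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$.

The standard proofs use the \emph{infinite fern} of Gouv\^ea and Mazur \cite{GM}. Each refinement of a generic crystalline representation determines a family of trianguline representations through it, called a \emph{leaf}, and crystalline points are dense in each leaf. Colmez \cite{Col} and Kisin \cite{Kis10} deduced density for $\GL_2$ over $\Q_p$. Chenevier \cite{Che11,Che13} found the principle that governs higher rank: \emph{the tangent spaces of the leaves span the tangent space of the deformation space}. After further work of Nakamura, Hellmann--Margerin--Schraen and Iyengar \cite{Nak14,HMS,Iye}, the case of $\GL_n$ was completed by B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP}.

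Conti, Moakher and Quast \cite{CMQ} study the trianguline variety of a split connected reductive group in order to extend this picture. They conjecture that the closure of the regular crystalline points is a union of irreducible components; the only case they record beyond $\GL_n$ is a result of Aoki for $\mathrm{GSp}_{2n}$. The Langlands program asks for more, since parameters take values in $L$-groups. Pa\v{s}k\=unas and Quast \cite{PQ} have developed deformation theory in that generality. The existing work on the fern, however, concerns groups that split at $p$. For instance, Hernandez and Schraen \cite{HS} assume this of their unitary groups and raise the problem of removing the assumption.

We treat all groups, including wildly ramified ones. This needs a new argument, because Chenevier's principle is false for them in general.

\subsection*{The closure of the crystalline points}
Let $L/\Q_p$ be a finite extension with ring of integers $\cO$ and residue field $k$. Let $\gG$ be a \emph{generalised reductive} group over $\cO$, that is, a smooth affine group scheme with $\gG^0$ reductive and $\gG/\gG^0$ finite. Let $\rhobar\colon\GK\to\gG(k)$ be continuous, with framed deformation ring $R^\square_\rhobar$ and rigid generic fiber $\cX_\rhobar$. We may assume that $\gG^0$ is split and that $\rhobar$ identifies $\gG/\gG^0$ with a Galois group $\Delta=\Gal(E/K)$.

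If $E/K$ is ramified, no lift of $\rhobar$ is crystalline, so we ask for the least possible ramification. A lift is \emph{pinned crystalline} if it is crystalline over $E$ and inertia, acting through its Weil--Deligne parameter, fixes a pinning of $\gG^0$. If $E/K$ is unramified, this just means crystalline. A lift is \emph{regular} if its Hodge--Tate cocharacters are regular.

\begin{maintheorem}[Theorem \ref{thm:closure}]\label{A}
Let $\cU\subseteq\cX_\rhobar$ be an admissible open subset. The Zariski closure in $\cU$ of its regular pinned crystalline points is a union of irreducible components of $\cU$.
\end{maintheorem}

There is no hypothesis on $p$, $K$, $\gG$ or $\rhobar$. The conjecture of \cite{CMQ} is the case $\gG=\gG^0$ and $\cU=\cX_\rhobar$.

\subsection*{Density among all $L$-parameters}
Now let $\gG={}^L\gH=\widehat\gH\rtimes\Gal(E/K)$ for a connected reductive group $\gH$ over $K$. There is a cocharacter $\nu$ of $\widehat\gH_{\bar k}$ such that $\lim_{z\to0}\nu(z)\rhobar\,\nu(z)^{-1}$ exists and is semisimple. Let $\fu_\nu$ be the part of $\Lie\widehat\gH_{\bar k}$ on which $\nu$ has positive weights.

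\begin{maintheorem}[Theorem \ref{thm:dense}]\label{B}
If $\rhobar$ is semisimple, or more generally if $H^2(\GK,\fu_\nu)=0$ for one such $\nu$, then the regular pinned crystalline points are Zariski dense in $\cX_\rhobar$ and in $\operatorname{Spec}R^\square_\rhobar$.
\end{maintheorem}

Every $p$-adic parameter has a conjugate with semisimple reduction. This gives an unconditional statement about the character variety of ${}^L\gH$, by which we mean the disjoint union of the rigid generic fibers of the deformation rings of pseudocharacters of $L$-parameters.

\begin{corollary*}[Corollary \ref{cor:ps}]
For every connected reductive group $\gH$ over $K$, the regular pinned crystalline points are Zariski dense in the character variety of ${}^L\gH$.
\end{corollary*}

For the non-semisimple $\rhobar$ excluded from Theorem \ref{B}, we do not prove that each component of $\cX_\rhobar$ contains a regular pinned crystalline point. By Theorem \ref{A}, this lifting problem is all that remains.

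\subsection*{Odd unitary groups}
For a disconnected group, refinements are indexed by the relative Weyl group, and there may be too few of them. Suppose that an element of $\Delta$ stabilizes a factor of type $A_{2n}$ and acts on it by an outer automorphism, as happens for $U(2n+1)$. Then the leaves fail to span the tangent space at \emph{every} generic point (Proposition \ref{prop:failure}). To first order, the fern looks as though it lay in a hypersurface.

The conormal vectors of such a hypersurface would satisfy a relation between Bloch--Kato logarithms, which we show cannot hold in an analytic family. Let $\sigma\ne\sigma'$ be embeddings of a $p$-adic field $K'$, and let $\delta$ be a generic crystalline character of $K'^\times$ with positive weights. For $e\in H^1(\delta)$ and $s\in H^1(\delta(1))$, the relation is
\begin{equation}\tag{$*$}\label{star}
\log_\sigma(s)\log_{\sigma'}(e)+\log_\sigma(e)\log_{\sigma'}(s)=0.
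\end{equation}

\begin{maintheorem}[Theorem \ref{thm:trans}]\label{C}
Let $\delta$ vary through unramified twists and changes of its $\sigma$-weight. If $s$ is an analytic function of $(\delta,e)$ near a given point, and \eqref{star} holds at the nearby crystalline characters with positive weights, then $\log_\sigma(s)=0$ at that point.
\end{maintheorem}

\subsection*{Proof of Theorem A}
Let $f$ vanish at the regular pinned crystalline points. It then vanishes on all leaves. For each refinement $\gB$ of a generic point, duality writes $df$ as $\exp(X_\gB)$, where $X_\gB$ lies in the nilradical of $\gB$. We show that $X_\gB$ does not change when $\gB$ crosses a wall of the relative root system. It then lies in two opposite nilradicals, so $df=0$. At a wall of type $\mathrm{SL}_2$ this is a $2\times2$ computation, a dual form of Chenevier's argument, and it settles the split case. At a wall of type $\mathrm{SU}_3$, linear algebra gives only \eqref{star}. We let the point move along the leaf and apply Theorem \ref{C}.

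\subsection*{Proof of Theorem C}
Perrin-Riou \cite{PR} discovered that the Bloch--Kato exponential interpolates $p$-adically only after multiplication by an Euler factor. In weight $m$, this factor involves the $m$-th power of a uniformizer, which is not an analytic function of $m$. The factors for $\delta$ and $\delta(1)$ differ, and differentiating \eqref{star} with respect to $e$ shows that their ratio would be analytic. We need no explicit reciprocity law: as a function of the unramified twist, the ratio is determined up to a monomial by its zeros and poles. For this reason the ramification of $K'$ plays no role.

\smallskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:prelim} introduces generic points and refinements. Section \ref{sec:leaves} constructs the leaves. Section \ref{sec:trans} proves Theorem \ref{C} and involves no reductive groups. Sections \ref{sec:closure} and \ref{sec:comp} prove Theorems \ref{A} and \ref{B}.

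\smallskip
\noindent\textbf{Notation.}
\begin{enumerate}
\item We enlarge $L$ whenever convenient. In particular, a point under discussion is taken to be $L$-rational.
\item For a $p$-adic field $K'$, we write $W_{K'}$ and $I_{K'}$ for its Weil and inertia groups, $q_{K'}$ for the order of its residue field, and $\Sigma_{K'}$ for its set of embeddings into $L$.
\item The cyclotomic character has weight $1$. ``Positive weights'' means that all Sen weights are integers $\ge1$.
\item We fix a $\gG$-invariant nondegenerate symmetric form on $\fg=\Lie\gG_L$. For a Borel subgroup $\gB\subseteq\gG^0$, we write $\gU$ for its unipotent radical, $\fb\supseteq\fu$ for the Lie algebras, $\ft=\fb/\fu$, and $\widetilde\gB=N_\gG(\gB)$. The sum of the positive coroots is $\nu_\gB$.
\end{enumerate}

\section{Preliminaries on crystalline parameters}\label{sec:prelim}

\subsection{Cohomology of $\PG$-modules}\label{sec:facts}
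We use the following facts about $\PG$-modules $D$ over the Robba ring $\cR$ of a $p$-adic field $K'$.
\begin{enumerate}
\item[(F1)] Over an affinoid base, $R\Gamma(D)$ is a perfect complex in degrees $[0,2]$. It commutes with base change, satisfies Tate duality, and has Euler characteristic $-[K':\Q_p]\operatorname{rank}D$. It computes Galois cohomology when $D$ comes from a representation. A module of rank one is locally isomorphic to $\cR(\delta)$ for a unique character $\delta$ of $K'^\times$. See \cite[\S2.3, \S4.4, Theorem 6.2.14]{KPX}.
\item[(F2)] Over a field, $D$ corresponds to a $B$-pair $(W_e,W^+_\dR)$, and $R\Gamma(D)$ is the Galois cohomology of $[W_e\oplus W_\dR^+\to W_\dR]$ \cite{BerB,Nak09}. This gives an exact sequence
\[0\to H^0(D)\to D_\cris(D)^{\varphi=1}\to D_\dR(D)/\Fil^0\xrightarrow{\exp}H^1(D).\]
If $D$ has positive weights, then $W^+_\dR$ has no Galois cohomology. If moreover $D$ is de Rham and $D_\cris(D)^{\varphi=1}=H^2(D)=0$, then $\exp\colon D_\dR(D)\to H^1(D)$ is bijective by a dimension count. Its inverse is $\log=(\log_\sigma)_{\sigma\in\Sigma_{K'}}$.
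\item[(F3)] De Rham $\PG$-modules are equivalent, as an exact tensor category, to filtered $(\varphi,N,\mathcal G_{K'})$-modules \cite{BerF}. Such a filtered module amounts to a Weil--Deligne representation together with an arbitrary filtration of its underlying space for each $\tau\in\Sigma_{K'}$ \cite[\S\S3--4]{BS}. Saturated submodules correspond to Weil--Deligne subrepresentations.
\end{enumerate}

The completion of $\cX_\rhobar$ at a point $x$ pro-represents the framed deformations of $\rho_x$ \cite[\S3]{PQ}. Hence $T_x\cX_\rhobar=Z^1(\GK,\fg)$, and $\cX_\rhobar$ is smooth at $x$ if $H^2(\GK,\fg)=0$.

\subsection{Refinements}
Let $\rho$ be a de Rham lift of $\rhobar$. Applying (F3) to all representations of $\gG$ gives a Weil--Deligne parameter $(r\colon W_K\to\gG(L),\,N)$ and parabolic subgroups $\gF_\tau\subseteq\gG^0$ for $\tau\in\Sigma_K$. We identify $D_\dR(\fg)$ with $\bigoplus_\tau\fg$. On the $\tau$-component, $\Fil^0$ is $\Lie\gF_\tau$ and $\Fil^1$ is its nilradical. The lift is regular when all $\gF_\tau$ are Borel subgroups.

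Assume that $\rho$ is pinned crystalline: $N=0$, $r(I_E)=1$, and $r(I_K)$ fixes a pinning. Let $\phi_r\in\gG^0(L)$ be the image of a Frobenius element of $W_E$. It commutes with $r(W_K)$, because $W_E/I_E$ is central in $W_K/I_E$.

\begin{definition}\label{def:generic}
A \emph{refinement} of $\rho$ is a Borel subgroup normalized by $r(W_K)$ which belongs to a pinning fixed by $r(I_K)$. A regular pinned crystalline $\rho$ is \emph{generic} if:
\begin{enumerate}
\item $\phi_r$ lies in a maximal torus $\gT$, and $\alpha(\phi_r)\notin\{1,q_E,q_E^{-1}\}$ for every root $\alpha$;
\item every Borel subgroup containing $\gT$ is opposite to every $\gF_\tau$.
\end{enumerate}
\end{definition}

Suppose that $r(W_K)$ normalizes $\gB$. For a simple root $\alpha$, let $K_\alpha\subseteq E$ be the fixed field of its stabilizer in $\Delta$. The finite group $r(I_K)$ normalizes some maximal torus of $\gB$. Therefore $\gB$ is a refinement if and only if
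\begin{equation}\label{eq:pinned}
\text{$I_{K_\alpha}$ acts trivially on the line $\fg_\alpha\subseteq\fu/[\fu,\fu]$ for every simple root $\alpha$.}
\end{equation}
In that case, any $r(I_K)$-stable maximal torus of $\gB$ can be used in the pinning. Under condition (1), the torus $\gT$ is the connected centralizer of $\phi_r$. It is then normalized by $r(W_K)$ and contained in every refinement.

\begin{lemma}\label{lem:ref}
Every pinned crystalline $\rho$ has a refinement. Suppose that $\rho$ is generic, that $\gB$ is a refinement, and that $O$ is a $\Delta$-orbit of simple roots. Let $w_O$ be the longest element of the Weyl group generated by $O$. Then $\gB_O=w_O\gB w_O^{-1}$ is a refinement. Finitely many steps of this kind lead from $\gB$ to its opposite with respect to $\gT$.
\end{lemma}

\begin{proof}
Let $\mathsf C$ be the connected centralizer of $r(I_K)$. Its Lie algebra contains a regular nilpotent element of $\fg$, namely the sum of the vectors of a fixed pinning. Hence each Borel subgroup of $\mathsf C$ lies in a unique Borel subgroup of $\gG^0$, and the latter is $\mathsf C$-conjugate to that of the pinning. A Frobenius element of $W_K$ normalizes a Borel subgroup of $\mathsf C$ \cite[7.2]{Ste}. This gives a refinement.

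The element $w_O$ is fixed by $r(W_K)$, and its Tits lift is fixed by $r(I_K)$. Conjugating the pinning by this lift shows that $\gB_O$ is a refinement. Finally, a refinement $\gB'$ which is not opposite to $\gB$ has a simple root that is positive for $\gB$. The same holds for the whole orbit $O$ of that root, so $\gB'_O$ has fewer roots in common with $\gB$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\cU\subseteq\cX_\rhobar$ be an admissible open subset. Every regular pinned crystalline point $x\in\cU$ lies in the Zariski closure of the generic points of $\cU$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the scheme of pairs consisting of a homomorphism $W_K/I_E\to\gG$ over $\Delta$ and a family of Borel subgroups $(\gF_\tau)_\tau$. Genericity defines a conjugation-invariant open subscheme $\mathcal M^{\rm gen}$. Here we use that the conjugacy class of the restriction to the finite group $I_K/I_E$ is locally constant.

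Let $\mathcal Y\subseteq\cU$ be the closed subspace of lifts that are crystalline over $E$ with the Hodge type of $x$. Over $\mathcal Y$, the filtered module is locally free and commutes with base change \cite{Kis08,BG}. After trivializing its underlying torsor near $x$, we get a map from a neighborhood of $x$ in $\mathcal Y$ to $\mathcal M$. It suffices to find a formal arc in $\mathcal Y$, centered at $x$, whose generic point maps to $\mathcal M^{\rm gen}$. Indeed, the non-generic locus is then nowhere dense in some irreducible component through $x$.

Choose a refinement $\gB$, a pinning of it fixed by $r(I_K)$, and a Frobenius element $\Phi\in W_K$. Over $L[[u]]$, set
\[r_u|_{I_K}=r|_{I_K},\qquad r_u(\Phi)=\nu_\gB(1+u)\,r(\Phi).\]
Every root is nonconstant on the image of $\phi_{r_u}$ in $\gB/\gU$, so condition (1) of Definition \ref{def:generic} holds over $L((u))$. Since the flag variety is smooth, we can deform the $\gF_\tau$ over $L[[u]]$ so that condition (2) holds over $L((u))$ as well. Modulo $u^n$, the resulting filtered modules are successive extensions of weakly admissible ones, hence admissible. They define the required arc.
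\end{proof}

\section{The leaves of the fern}\label{sec:leaves}

For connected groups, the results of this section are variants of results of \cite{CMQ}, where Pl\"ucker data are used following Drinfeld and de Daruvar. We give direct proofs that apply to disconnected groups.

\subsection{Construction}
A representation with values in $\gG$ gives a $\gG$-torsor $D$ over the Robba ring, with an action of $\varphi$ and $\Gamma$. A \emph{triangulation} is a $\PG$-stable reduction of $D$ to $\widetilde\gB$. Equivalently, it is a stable subbundle of Borel subalgebras in $D(\fg)$. Given a triangulation at a point $y$, or over a space $\cS$, we write $W_y$, or $W_\cS$, for the $\PG$-module attached to a representation $W$ of $\widetilde\gB$.

Let $x$ be generic and let $\gB$ be a refinement. By (F3), $\fb$ defines a saturated submodule of $D(\fg)$. It consists of Borel subalgebras after inverting Fontaine's period $t$, hence everywhere, since this condition is closed in the Grassmannian. So $\gB$ defines a triangulation. Condition (1) of Definition \ref{def:generic} and duality give, for $y=x$ and every $\widetilde\gB$-subquotient $W$ of $\fg$,
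\begin{equation}\label{eq:van}
H^2(W_y)=0,\qquad\text{and}\qquad H^0(W_y)=H^2(W_y(1))=0\ \text{ if $W$ has no zero weight.}
\end{equation}
By condition (2), $\fu_x$ has positive weights.

\begin{proposition}\label{prop:leaf}
There is a smooth locally closed subspace $\cS=\cS_{x,\gB}\subseteq\cX_\rhobar$ through $x$, carrying a triangulation that extends the one at $x$, such that for every $y\in\cS$:
\begin{enumerate}
\item the vanishing \eqref{eq:van} holds;
\item the completion of $\cS$ at $y$ pro-represents the deformations of $\rho_y$ together with its triangulation;
\item $T_y\cS$ is the preimage in $Z^1(\GK,\fg)$ of $H^1(\fb_y)\subseteq H^1(\fg_y)$, so that $T_y\cX_\rhobar/T_y\cS=H^1((\fg/\fb)_y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $V=\bigwedge^{\dim\fu}\fg$. The line $\det\fu$ embeds $\gG/\widetilde\gB$ in $\mathbb P(V)$. By (F1), a triangulation over an affinoid is therefore given locally by a character $\kappa$ of $K^\times$ and a map $\cR(\kappa)\to D(V)$, up to scalars, which is a subbundle and satisfies the equations of $\gG/\widetilde\gB$.

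Work near the given point of the product of $\cX_\rhobar$ with the space of characters $\kappa$. Represent $R\Gamma(D(V)(\kappa^{-1}))$ by a complex $P^0\to P^1\to P^2$ of vector bundles. The lines in $P^0$ that map to zero form a closed subspace of $\mathbb P(P^0)$. The equations of $\gG/\widetilde\gB$ express the vanishing of finitely many classes in $H^0$ of $\PG$-modules, which is a closed condition by (F1). The subbundle condition says that $D(V)^\vee\to\cR(\kappa^{-1})$ is surjective. Using $\varphi$, it can be tested on one closed annulus, and there it spreads from a point to an affinoid neighborhood. We obtain a rigid space $\cS\to\cX_\rhobar$ satisfying (2). By semicontinuity, it satisfies (1) after shrinking.

Consider a small extension $A'\to A$ of Artinian algebras and a triangulated deformation of $\rho_y$ over $A$. As $H^2(\fg_y)=0$, the representation has a lift $\rho'$ to $A'$. The flag variety is smooth, so the lifts of the Borel subbundle form a torsor under $(\fg/\fb)_y$, with an action of $\varphi$ and $\Gamma$. A stable lift exists exactly when the class of this torsor in $H^1((\fg/\fb)_y)$ vanishes. It is then unique, since $H^0((\fg/\fb)_y)=0$. Changing $\rho'$ by a cocycle changes the class by the image of that cocycle. The map $H^1(\fg_y)\to H^1((\fg/\fb)_y)$ is onto, because $H^2(\fb_y)=0$. Hence $\cS$ is smooth, with the tangent space described in (3). In particular, $\cS\to\cX_\rhobar$ is an immersion near $x$.
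\end{proof}

\subsection{Classical points}

\begin{lemma}\label{lem:dR}
Let $\mathsf Q=\gM\ltimes\gU$ be a linear algebraic group with $\gU$ unipotent. Let $\nu$ be a central cocharacter of $\gM$ with positive weights on $\fu=\Lie\gU$. Let $D$ be a $\mathsf Q$-valued $\PG$-module over $L$ whose pushout to $\gM$ is de Rham, and suppose that $D(\fu)$ has positive weights. Then $D$ is de Rham, and its inertial type is $\gU$-conjugate to that of the pushout.
\end{lemma}

\begin{proof}
The $\mathsf Q$-representation $L\,d\nu\oplus\fu$ is an extension of the trivial representation by $\fu$. By (F2), $d\nu$ lifts to a Galois-invariant element $h$ of $W_\dR^+(D(\Lie\mathsf Q))$. Let $V$ be a representation of $\mathsf Q$, filtered by the weights of $\nu$. Then $h$ acts on $W^+_\dR(D(V))$, preserves the filtration, and acts by $i$ on the $i$-th graded piece. Its eigenspaces split the filtration equivariantly. The graded pieces come from $\gM$, so $D(V)$ is de Rham. The last assertion holds because a finite group has trivial $H^1$ with values in a unipotent group of characteristic zero.
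\end{proof}

Over $E$, each character $\chi$ of $\gB/\gU$ gives a module of rank one on $\cS$, and so a character $\delta_\chi\colon E^\times\to\cO(\cS)^\times$. Their weights define a map
\[\wt\colon\cS\longrightarrow(\ft^{\Sigma_E})^\Delta.\]
Its differential is the composite of the surjections
\begin{equation}\label{eq:dwt}
T_y\cS\to H^1(\fb_y)\to H^1(\ft_y)=\Hom_{\rm cont}(E^\times,\ft)^\Delta\to(\ft^{\Sigma_E})^\Delta,
\end{equation}
so $\wt$ is smooth. We take $\cS$ to be a small polydisc and $\wt$ a coordinate projection. For a simple root $\alpha$, the line $\fg_\alpha\subseteq\fu/[\fu,\fu]$ also gives a character $\delta^\alpha\colon K_\alpha^\times\to\cO(\cS)^\times$, with $\delta_\alpha=\delta^\alpha\circ N_{E/K_\alpha}$.

Let $\Lambda^+\subset(\ft^{\Sigma_E})^\Delta$ be the monoid of invariant tuples of dominant cocharacters. Given an integer $M\ge1$, call $y\in\cS$ \emph{classical} if $\wt(y)\in\wt(x)+M\Lambda^+$. The classical points are Zariski dense in $\cS$.

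\begin{proposition}\label{prop:classical}
Let $\cS$ be small enough and $M$ divisible enough. Then every classical point is regular and pinned crystalline, and its triangulation comes from a refinement. Generic points are Zariski dense in the fiber of $\wt$ through any classical point.
\end{proposition}

\begin{proof}
Let $\delta$ be one of the $\delta^\alpha$, or one of the $\delta_\chi$ with $\chi$ in a fixed basis. At $x$ it is crystalline, that is, algebraic on units; for $\delta^\alpha$ this is \eqref{eq:pinned}. At a classical point $y$, its restriction to units is an algebraic character times a character of finite order. The latter is uniformly close to $1$ when $\cS$ is small and $M$ is divisible enough, so it is trivial.

By Lemma \ref{lem:dR}, the $\widetilde\gB$-valued module at $y$ is de Rham. Its parameter $(r_y,N_y)$ is trivial on $I_E$ and satisfies \eqref{eq:pinned}. Write $\wt(y)=\wt(x)+(m_\sigma)_\sigma$, and let $\alpha$ be a positive root. If all $\langle\alpha,m_\sigma\rangle$ vanish, then $\alpha(\phi_{r_y})$ is close to $\alpha(\phi_{r_x})$. Otherwise their $p$-adic valuations differ by at least $M/[E:\Q_p]$. In both cases, condition (1) of Definition \ref{def:generic} holds at $y$. This forces $N_y=0$. The weights are strictly dominant, so $y$ is regular.

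For the last assertion, repeat the proof of Lemma \ref{lem:approx} on the fiber of $\wt$, with the constant family $r_u=r_y$. The triangulation deforms along the resulting arc by (F3). The arc therefore lies in the fiber, by Proposition \ref{prop:leaf}(2).
\end{proof}

\section{A transcendence theorem for Bloch--Kato logarithms}\label{sec:trans}

\subsection{A family of characters}\label{sec:family}
Let $K'$ be a $p$-adic field with uniformizer $\pi$, and put $q=q_{K'}$ and $\Sigma=\Sigma_{K'}$. Write $\unr(a)$ for the unramified character sending $\pi$ to $a$. A crystalline character has the form $\delta=\unr(\phi)\prod_{\tau\in\Sigma}\tau^{k_\tau}$, and we set $\phi(\delta)=\phi$. Then $\phi(\delta(1))=\phi(\delta)/q$. If all $k_\tau\ge1$, then (F2) and \cite[Proposition 6.2.8]{KPX} give
\begin{equation}\label{eq:res}
H^0(\delta)=0,\qquad \ker(\exp)\ne0\iff\phi(\delta)=1,\qquad H^2(\delta)\ne0\iff\phi(\delta)=q^{-1}.
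\end{equation}
We identify $D_\dR(\delta(1))$ with $D_\dR(\delta)$ in the usual way.

Fix $\sigma\neq\sigma'$ in $\Sigma$. Fix a crystalline character $\delta_0$ with weights $k_\tau\ge1$ and with $\phi_0=\phi(\delta_0)\notin\{1,q,q^{-1}\}$. Let $\mathbb D$ be a small closed disc around $0$. On $Y=\mathbb D\times\Gm$, consider the character
\[\delta_{w,a}(\pi^nu)=\delta_0(\pi^nu)\,a^n\exp\big(w\,\sigma(\log u)\big),\qquad u\in\cO_{K'}^\times.\]
If $M$ is divisible enough and $m\in M\Z_{\ge0}$, then $\delta_{m,a}$ is crystalline with positive weights, and
\[\phi(\delta_{m,a})=\phi_0\,a\,\sigma(\pi)^{-m}.\]
Near $(w,a)=(0,1)$, the groups $H^1(\delta_{w,a})$ and $H^1(\delta_{w,a}(1))$ form vector bundles $\mathscr H$ and $\mathscr H'$ of rank $|\Sigma|$. For $M$ large, both logarithms are defined at all points $(m,a)$ close to $(0,1)$.

\begin{theorem}\label{thm:trans}
Let $\cV$ be a neighborhood of a point $(0,1,e_0)$ in the total space of $\mathscr H$. Let $s$ be an analytic section over $\cV$ of the pullback of $\mathscr H'$. Suppose that, for some $M$ as above,
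\begin{equation}\label{eq:rel}
\log_\sigma(s)\otimes\log_{\sigma'}(e)+\log_\sigma(e)\otimes\log_{\sigma'}(s)=0
\end{equation}
at every $(m,a,e)\in\cV$ with $m\in M\Z_{\ge0}$. Then $\log_\sigma(s)=0$ at $(0,1,e_0)$.
\end{theorem}

The statement is local, but the proof uses all of $Y$.

\begin{lemma}\label{lem:pic}
Every line bundle on $Y$ or on $\Gm$ is trivial. Every analytic unit on $\Gm$ is a monomial $ca^n$.
\end{lemma}

\begin{proof}
The last assertion follows from Newton polygons. Line bundles on $Y_n=\mathbb D\times\{|p|^n\le|a|\le|p|^{-n}\}$ are trivial \cite[Theorem 3.25]{vdP}. Choose generators $\ell_n$ on the $Y_n$. The unit $\ell_{n+1}/\ell_n$ has the form $c(w)a^j(1+h_n)$, where $c$ is a unit on $\mathbb D$, and where $h_n$ has norm $<1$ on $Y_n$ and no constant term in $a$. Rescaling the $\ell_n$ in turn, we may assume that $c(w)a^j=1$. Then $h_n$ has norm at most $|p|^{n-i}$ on $Y_i$, so the $\ell_n$ converge to a generator on $Y$. The same proof works for $\Gm$.
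\end{proof}

\subsection{Euler factors}
Let $\delta$ be the universal character on $Y$, and let $\tau\ne\sigma$. Its $\tau$-weight is the constant $k_\tau$. The inclusion $\cR(\delta)\subseteq\cR(\delta\tau^{-k_\tau})$ induces a map on $R\Gamma$, whose cone is a perfect complex. At each point of $Y$, the cone computes the Galois cohomology of the $\tau$-component of $t^{-k_\tau}W_\dR^+(\delta)/W_\dR^+(\delta)$. This module has Sen weights $0,\dots,k_\tau-1$, so its cohomology has dimension one in degrees $0$ and $1$ and vanishes otherwise. Since $Y$ is reduced, $H^0$ of the cone is a line bundle $\mathscr D_\tau$ whose formation commutes with base change.

Choose a generator $d_\tau$ of $\mathscr D_\tau$ on $Y$, and let $b_\tau\in H^1(\delta)$ be its boundary. On a slice $\{m\}\times\Gm$ with $m\in M\Z_{\ge0}$, the bundle $\mathscr D_\tau$ is $D_\dR(\delta)_\tau$, and $b_\tau=\exp(d_\tau)$. On this slice, the same construction applies to $\sigma$. It gives a generator $d_{\sigma,m}$ of $D_\dR(\delta)_\sigma$ and a class $b_{\sigma,m}=\exp(d_{\sigma,m})$.

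Choose also a generator $\ell$ of $(\det R\Gamma(\delta))^{-1}$ on $Y$. Where $H^0$ and $H^2$ vanish, it generates $\det H^1(\delta)$. On that locus, define an analytic linear form $\xi$ on $H^1(\delta)$ by
\[e\wedge\bigwedge_{\tau\ne\sigma}b_\tau=\xi(e)\,\ell,\qquad\text{and put}\qquad\mathcal E_m(a)=\xi(b_{\sigma,m}).\]
Make the same constructions for $\delta(1)$, and denote the results by $d'_\tau,b'_\tau,\xi',\mathcal E'_m$. We take $d'_{\sigma,m}=d_{\sigma,m}$. By Lemma \ref{lem:pic}, we have $d'_{\sigma'}=u_m(a)\,d_{\sigma'}$ on $\{m\}\times\Gm$ for a monomial $u_m$.

\begin{lemma}\label{lem:euler}
Put $z_j=\phi_0^{-1}q^j\sigma(\pi)^m$. There are $c\in L^\times$ and integers $n,n_{-1},n_0,n_1$, all depending on $m$, such that $n_1\neq0$ and
\[\frac{\mathcal E_m}{u_m\mathcal E'_m}=c\,a^n\prod_{j=-1}^{1}(a-z_j)^{n_j}.\]
\end{lemma}

\begin{proof}
The function $\mathcal E_m$ is the determinant of the map of perfect complexes $\exp\colon D_\dR(\delta)[-1]\to R\Gamma(\delta)$ on $\Gm$. By \eqref{eq:res}, this map is an isomorphism away from $z_0$ and $z_{-1}$. So $\mathcal E_m$ is meromorphic, with divisor supported at these two points. Likewise, the divisor of $\mathcal E'_m$ is supported at $z_1$ and $z_0$. At $z_1$, the groups $H^0(\delta(1))$ and $H^2(\delta(1))$ vanish, while $\exp$ has a kernel. Hence $\mathcal E'_m(z_1)=0$. We conclude by Lemma \ref{lem:pic}.
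\end{proof}

\subsection{Proof of Theorem \ref{thm:trans}}
Near $(0,1)$, complete $(b_\tau)_{\tau\ne\sigma}$ to a basis of $\mathscr H$. Let $\eta$ be the coefficient of $b_{\sigma'}$ in this basis, and define $\eta'$ on $\mathscr H'$ in the same way. We may assume that $\cV$ is a closed polydisc in the resulting coordinates, with $|a-1|<1$ on $\cV$, and that it meets every slice $w=m$ with $m\in M\Z_{\ge0}$. On such a slice,
\begin{align*}
\log_\sigma(e)&=\frac{\xi(e)}{\mathcal E_m}\,d_{\sigma,m},&\log_{\sigma'}(e)&=\big(\eta(e)+\epsilon_m\xi(e)\big)\,d_{\sigma'},\\
\log_\sigma(s)&=\frac{\xi'(s)}{\mathcal E'_m}\,d_{\sigma,m},&\log_{\sigma'}(s)&=\big(\eta'(s)+\epsilon'_m\xi'(s)\big)\,u_m\,d_{\sigma'}.
\end{align*}
Here $\epsilon_m$ and $\epsilon'_m$ are functions of $a$ alone. We know nothing about their dependence on $m$.

It suffices to show that $\xi'(s)$ vanishes identically on $\cV$. Suppose that it does not. It then vanishes identically on only finitely many slices. On each of the others, \eqref{eq:rel} becomes
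\[\frac{\mathcal E_m}{u_m\mathcal E'_m}\left(\frac{\eta(e)}{\xi(e)}+\epsilon_m\right)+\frac{\eta'(s)}{\xi'(s)}+\epsilon'_m=0.\]
Let $\partial$ be differentiation with respect to $e$ in the direction $b_{\sigma'}$. It kills $\xi(e)$ and all functions of $a$, and $\partial\eta(e)=1$. Applying it removes the unknown terms and gives
\[\frac{\mathcal E_m}{u_m\mathcal E'_m}=g|_{w=m},\qquad\text{where}\quad g=-\xi(e)\,\partial\!\left(\frac{\eta'(s)}{\xi'(s)}\right).\]
The function $g$ is meromorphic on $\cV$, nonzero, and independent of $m$.

Let $\theta=a\,\partial/\partial a$, and write $\theta(\theta g/g)=g_1/g_2$ with $g_1,g_2\in\cO(\cV)$ and $g_2\ne0$. By Lemma \ref{lem:euler}, for all but finitely many $m\in M\Z_{\geq0}$ we have
\begin{equation}\label{eq:Rm}
g_1|_{w=m}=R_m\cdot g_2|_{w=m},\qquad R_m(a)=-\sum_{j=-1}^1\frac{n_jz_ja}{(a-z_j)^2}.
\end{equation}
The rational function $R_m$ is nonzero, since $n_1\ne0$. The $n_j$ are integers, and $z_j\to0$ as $m\to+\infty$. Hence $R_m\to0$ uniformly on $|a|=1$.

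Fix $m$, and apply \eqref{eq:Rm} to $m+Mp^i$. These integers tend to $+\infty$, and they tend $p$-adically to $m$. Passing to the limit gives $g_1|_{w=m}=0$. By \eqref{eq:Rm} again, $g_2$ vanishes on all but finitely many slices. Thus $g_2=0$, a contradiction.\qed

\section{The closure of the crystalline points}\label{sec:closure}

\subsection{Conormal vectors}
Let $f$ be an analytic function on an open subset of $\cX_\rhobar$ that vanishes at all regular pinned crystalline points of that subset. Let $y$ be a generic point of the subset, and let $\gB$ be a refinement. By Proposition \ref{prop:classical}, $f$ vanishes on $\cS_{y,\gB}$. By Proposition \ref{prop:leaf}(3) and Tate duality, $df_y$ defines a class
\[s_\gB\in H^1((\fg/\fb)_y)^\vee=H^1(\fu_y(1)).\]
The logarithm is defined on this group, by (F2) and genericity. Put
\[X_\gB=\log(s_\gB)\in\textstyle\bigoplus_{\tau\in\Sigma_K}\fu.\]
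The image of $s_\gB$ in $H^1(\fg_y(1))=H^1(\fg_y)^\vee$ is $df_y$, which does not depend on $\gB$. Genericity gives $D_\cris(\fg_y(1))^{\varphi=1}=0$, so $\exp$ is injective on $D_\dR(\fg_y(1))/\Fil^0=D_\dR(\fg_y)/\Fil^1$. Therefore
\begin{equation}\label{eq:cong}
X_\gB-X_{\gB'}\in\Fil^1D_\dR(\fg_y)\quad\text{for any two refinements $\gB$ and $\gB'$.}
\end{equation}

\subsection{Crossing a wall}

\begin{lemma}\label{lem:matrix}
Let $\fb^-\supset\fu^-$ be the lower triangular Borel subalgebra of $\mathfrak{sl}_n$ and its nilradical. Let $g$ be upper unitriangular, with $g\fb^-g^{-1}$ opposite to $\fb^-$. Let $Z\in g\fu^-g^{-1}$ have zero diagonal.
\begin{enumerate}
\item If $n=2$, then $Z=0$.
\item If $n=3$, then $Z_{12}\,g_{23}+g_{12}\,Z_{23}=0$. If moreover $Z_{12}=Z_{23}=0$, then $Z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=2$, the matrix $gE_{21}g^{-1}$ has diagonal $(g_{12},-g_{12})$, and $g_{12}\ne0$.

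For $n=3$, put $a=g_{12}$, $b=g_{23}$, $c=g_{13}$ and $c'=ab-c$. The opposition hypothesis says that $cc'\ne0$. Write $Z=g(x_1E_{21}+x_2E_{32}+x_3E_{31})g^{-1}$. Then
\[Z_{11}=ax_1+cx_3,\quad Z_{33}=-bx_2+c'x_3,\quad Z_{12}=cx_2-aZ_{11},\quad Z_{23}=c'x_1+bZ_{33}.\]
As $Z_{11}=Z_{33}=0$, we get $bZ_{12}+aZ_{23}=cc'x_3-cc'x_3=0$. If $Z_{12}=Z_{23}=0$, then $x_1=x_2=0$, and so $x_3=0$.
\end{proof}

\begin{proposition}\label{prop:wall}
Let $x$ be a generic point of the domain of $f$, let $\gB$ be a refinement, and let $O$ be an orbit of simple roots. Then $X_\gB=X_{\gB_O}$ at $x$.
\end{proposition}

\begin{proof}
Let $\mathfrak p$ be the parabolic subalgebra generated by $\Lie\gB$ and $\Lie\gB_O$. The Dynkin diagram of its semisimple quotient is a forest with a transitive group of automorphisms. So this quotient is a power of $\mathfrak{sl}_2$ or a power of $\mathfrak{sl}_3$.

\emph{Step 1: reduction to a simple factor.} Fix $\tau\in\Sigma_K$ and a simple factor. Write $\gF_\tau=n_\tau\gB^-n_\tau^{-1}$, where $n_\tau\in\gU$ and $\gB^-$ is opposite to $\gB$ with respect to $\gT$. Let $g$ and $Z$ be the images in the factor of $n_\tau$ and of $(X_\gB-X_{\gB_O})_\tau$. The upper triangular part of $Z$ comes from $X_\gB$, its lower triangular part comes from $-X_{\gB_O}$, and its diagonal is zero. By \eqref{eq:cong}, and since $\gF_\tau$ is opposite to $\gB_O$, the pair $(g,Z)$ satisfies the hypotheses of Lemma \ref{lem:matrix}.

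If all these matrices $Z$ vanish, then $X_\gB$ lies in the nilradical of $\mathfrak p$. In that case, $X_\gB-X_{\gB_O}$ lies in the intersection of $\Lie\gB_O$ with $\Fil^1$, which is zero. This settles the case of $\mathfrak{sl}_2$. In the case of $\mathfrak{sl}_3$, let $\fv=\bigoplus_{\beta\in O}\fg_\beta$, viewed as a quotient of $\fu$. By Lemma \ref{lem:matrix}(2), it is enough to prove that $X_\gB$ maps to zero in $\bigoplus_\tau\fv$.

\emph{Step 2: two classes on the leaf.} Let $\cS=\cS_{x,\gB}$, fix $\alpha\in O$, and put $K'=K_\alpha$ and $\delta=\delta^\alpha$. After shrinking $\cS$, identify $\fv_\cS$ with the induction of $\cR(\delta)$ from $K'$ to $K$. By duality in families, $df$ gives a section of $H^1(\fu_\cS(1))$. Let $s$ be its image in $H^1(\fv_\cS(1))=H^1(\delta(1))$.

The element $h=\frac12d\nu_\gB\in\ft$ is $\widetilde\gB$-invariant. Pull back $0\to\fu\to\fb\to\ft\to0$ along $Lh\subseteq\ft$, and push out along $\fu\to\fv$. This gives an extension of $\widetilde\gB$-representations
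\[0\to\fv\to\mathfrak e\to L\to0,\]
and hence a section $e$ of $H^1(\fv_\cS)=H^1(\delta)$.

At a classical point $y$, the root lines in $D_\dR(\fv_y)=\bigoplus_\tau\fv$ are the lines $D_\dR(\delta_y)_\sigma$ for $\sigma\in\Sigma_{K'}$. The involution of $O$ that exchanges adjacent roots commutes with $\Delta$, so it comes from an automorphism of $K'/K$ of order two. It thus induces an involution $\sigma\mapsto\sigma'$ of $\Sigma_{K'}$ that has no fixed points and does not depend on $y$.

\emph{Step 3: the relation \eqref{eq:rel} holds at all classical points.} Let $y\in\cS$ be classical and generic, and use the notation of Step 1 at $y$. By (F2), $\log(e)$ is, up to a universal sign, the difference between the Frobenius-invariant lift of $1$ to $D_\dR(\mathfrak e_y)$ and its lift in $\Fil^0$. These lifts are $h\in\Lie\gT$ and $(\Ad(n_\tau)h)_\tau$. As $\beta(h)=1$ for $\beta\in O$, their difference is the image of $(\log n_\tau)_\tau$ in $\bigoplus_\tau\fv$.

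In each factor $\mathfrak{sl}_3$, the two components of $\log(e)$ are therefore $\pm(g_{12},g_{23})$. Those of $\log(s)$ are $(Z_{12},Z_{23})$. Lemma \ref{lem:matrix}(2) gives \eqref{eq:rel} at $y$, for every $\sigma$. On a classical fiber of $\wt$, the relation is analytic and the generic points are dense (Proposition \ref{prop:classical}). So it holds at all classical points.

\emph{Step 4: moving one weight.} Fix $\sigma\in\Sigma_{K'}$. Using a multiple of a fundamental coweight, choose $\omega\in\Lambda^+$ that increases the $\sigma$-weight of $\delta$ and leaves its other weights unchanged. Let $\cS'\subseteq\cS$ be the preimage under $\wt$ of the line through $\wt(x)$ with direction $\omega$. It is smooth. Near $x$ in $\cS'$, we have $\delta=\delta_{w,a}$ for analytic functions $w$ and $a$, in the notation of \S\ref{sec:family} with $\delta_0=\delta_x$. The character $\delta_x$ satisfies the hypotheses made there, because $x$ is generic.

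We claim that the map
\[\cS'\times\Gm\longrightarrow\mathscr H,\qquad(y,z)\longmapsto\big(w(y),a(y),z\,e(y)\big)\]
is a submersion at $(x,1)$. By \eqref{eq:dwt}, the direction $\omega$ moves $w$. The unramified homomorphism $E^\times\to Lh$ moves $a$ and fixes $w$. Finally, take a tangent vector whose class comes from $c\in H^1(\fu_x)$. It fixes $\wt$ and $\delta$. An element $X\in\fu$ acts on $\mathfrak e$ by killing $\fv$ and sending $h$ to the image of $-X$. So this tangent vector changes $e$ by the image of $\pm c$ in $H^1(\fv_x)$, up to a multiple of $e$, which the factor $\Gm$ absorbs. The map $H^1(\fu_x)\to H^1(\fv_x)$ is onto by \eqref{eq:van}. This proves the claim.

Choose a local section of the submersion through $(x,1)$, and pull back $s$ along it. For $M$ divisible enough, the points with $w\in M\Z_{\ge0}$ go to classical points. By Step 3, Theorem \ref{thm:trans} applies, and $\log_\sigma(s)=0$ at $x$. As $\sigma$ was arbitrary, $X_\gB$ maps to zero in $\bigoplus_\tau\fv$.
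\end{proof}

\begin{theorem}\label{thm:closure}
Let $\cU\subseteq\cX_\rhobar$ be an admissible open subset. The Zariski closure $\mathcal Z$ in $\cU$ of its regular pinned crystalline points is a union of irreducible components of $\cU$.
\end{theorem}

\begin{proof}
Give $\mathcal Z$ its reduced structure. By Lemma \ref{lem:approx}, each irreducible component of $\mathcal Z$ contains a generic point $x$ at which $\mathcal Z$ is smooth. By \eqref{eq:van}, $\cU$ is smooth at $x$ as well. Let $f$ be a function that vanishes on $\mathcal Z$ near $x$. By Lemma \ref{lem:ref} and Proposition \ref{prop:wall}, $X_\gB$ lies in the nilradicals of two opposite Borel subalgebras. Hence $X_\gB=0$ and $df_x=0$. It follows that $T_x\mathcal Z=T_x\cU$, so $\mathcal Z$ contains a neighborhood of $x$ in $\cU$.
\end{proof}

\subsection{Failure of the first-order argument}
The following result explains why Theorem \ref{thm:trans} is needed.

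\begin{proposition}\label{prop:failure}
Suppose that an element of $\Delta$ stabilizes a factor $\mathfrak{sl}_{2n+1}$ of $\fg$ and acts on it by an outer automorphism. Then $\sum_\gB T_x\cS_{x,\gB}\neq T_x\cX_\rhobar$ at every generic point $x$, where $\gB$ runs over all refinements.
\end{proposition}

\begin{proof}
Work in this factor and at one embedding $\tau$. A refinement orders the $2n+1$ eigenlines of $\gT$. The element of $r(W_K)$ that acts by an outer automorphism induces a permutation of these lines which reverses the order. So the middle line is the same for all refinements. Let $\Pi$ be the projector onto it. Let $\Pi_\gB$ be the middle projector for the torus $\gB\cap\gF_\tau$.

Then $X_\gB=\Pi-\Pi_\gB$ lies in the nilradical of $\gB$, and its class modulo $\Fil^1$ does not depend on $\gB$. This class is nonzero. Indeed, the line fixed by $\gF_\tau$ lies in no coordinate hyperplane, so it is not stable under $\Pi$. Thus $\exp(X_\gB)\in H^1(\fg_x(1))$ is a nonzero linear form on $T_x\cX_\rhobar$ that vanishes on the tangent space of every leaf.
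\end{proof}

\section{Crystalline points on every component}\label{sec:comp}

Let $\gG={}^L\gH$. We lift a semisimple parameter through a maximal torus. For tame groups, this method was developed by Lin \cite{Lin}.

\subsection{Semisimple parameters modulo $p$}
Semisimple means completely reducible. We use the following facts from \cite[\S\S3, 6]{BMR}, which hold for disconnected groups. A homomorphism with finite image is semisimple if and only if its conjugacy class is closed. Complete reducibility passes to normal subgroups, and it can be tested in the centralizer of a torus containing the subgroup. The centralizer of a completely reducible subgroup is reductive.

\begin{lemma}\label{lem:torus}
Let $\gM$ be a possibly disconnected reductive group over $\bar k$, and let $\rhobar_0\colon\GK\to\gM(\bar k)$ be semisimple. Then $\rhobar_0(\GK)$ normalizes a maximal torus, and $\rhobar_0(I_K)$ normalizes a Borel subgroup containing that torus.
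\end{lemma}

\begin{proof}
Let $I\supseteq P$ be the images of inertia and of wild inertia. Both are completely reducible. Let $\gS$ be a maximal torus of the reductive group $\mathsf C=Z_{\gM}(I)^0$. We claim that $\gT=Z_\gM(\gS)^0$ is a torus.

Suppose not. The $p$-group $P$ normalizes a Borel subgroup of $\gT$, since the number of points of the flag variety over a large finite field is prime to $p$. It has infinitely many fixed points on the unipotent radical of that Borel subgroup. So the reductive group $Z_\gT(P)^0$ is not a torus. The cyclic group $I/P$ has order prime to $p$, and therefore stabilizes a Borel pair of $Z_\gT(P)^0$ \cite[7.5]{Ste}. The sum of the positive coroots of this pair commutes with $I$ and with $\gS$. It is not central in $\gT$, so it does not lie in $\gS$. This contradicts the maximality of $\gS$ and proves the claim. A general cocharacter of $\gS$ now defines an $I$-stable Borel subgroup containing $\gT$.

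Let $\Phi$ be a Frobenius element. Then $\rhobar_0(\Phi)$ normalizes a Borel subgroup of $\mathsf C$ \cite[7.2]{Ste}, and we may choose $\gS$ inside it. Write $\rhobar_0(\Phi)=un$, where $u$ lies in the unipotent radical of that Borel subgroup and $n$ normalizes $\gS$. Conjugate $\rhobar_0$ by the sum of the positive coroots of $\mathsf C$ and pass to the limit. The result agrees with $\rhobar_0$ on $I_K$ and sends $\Phi$ to $n$, so it has the required properties. It is conjugate to $\rhobar_0$, whose conjugacy class is closed.
\end{proof}

\subsection{Construction of lifts}
Let $\mu$ be the group of $p$-power torsion points of $Z(\gH)^0(K)$. The image of a lift $\rho$ in ${}^L\gH/\widehat\gH^{\rm der}$ corresponds to a character of $Z(\gH)^0(K)$. We call it the central character of $\rho$.

\begin{proposition}\label{prop:lift}
Suppose that $\rhobar_0=\lim_{z\to0}\nu(z)\rhobar\,\nu(z)^{-1}$ is semisimple and that $H^2(\GK,\fu_\nu)=0$. For every character $\psi$ of $\mu$, there is a regular pinned crystalline lift of $\rhobar$ whose central character restricts to $\psi$.
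\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:torus} to the centralizer of $\nu$. After conjugation, $\rhobar_0$ normalizes the standard torus $\widehat\gT$, which contains $\nu$, and $\rhobar_0(I_K)$ normalizes the standard Borel subgroup. Modulo $\widehat\gT$, the parameter $\rhobar_0$ is then an unramified cocycle in the Weyl group. It sends $\Phi$ to an element $w$ fixed by $I_K$. The Tits lift of $w$ is fixed by $I_K$ as well. It defines a parameter
\[r_0\colon\GK\to N(\widehat\gT)(\cO)\rtimes\Delta\]
with finite image, whose restriction to $I_K$ is the pinned action. We have $\rhobar_0=\bar c\,\bar r_0$ for a cocycle $\bar c$ with values in $\widehat\gT(\bar k)$.

Let $\bT$ be the $K$-torus dual to $\widehat\gT$ with the action given by $r_0$. It contains $Z(\gH)^0$. We use the Langlands correspondence for tori with coefficients in $\overline\Z_p^\times$ and in $\bar k^\times$, which is natural in the torus and in the coefficients \cite{Bir}. The class of $\bar c$ gives a character $\bar\chi\colon\bT(K)\to\bar k^\times$.

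The torsion subgroup of $\bT(K)$ is finite, so each of its characters is the restriction of an algebraic character $\lambda$ of $\Res_{K/\Q_p}\bT$. Require that $\lambda$ lift $\bar\chi$ on the prime-to-$p$ torsion and agree with $\psi$ on $\mu$. The solutions form a coset of a subgroup of finite index. We can therefore also require that the cocharacters of $\widehat\gT$ defined by $\lambda$ be regular and positive on $\fu_\nu$. Choose a lift $\chi\colon\bT(K)\to\overline\Z_p^\times$ of $\bar\chi$ that equals $\lambda$ on the maximal compact subgroup. Choose a corresponding cocycle $c$ lifting $\bar c$, and put $\rho_0=c\,r_0$.

We check that $\rho_0$ is pinned crystalline. Let $E'/K$ be the Galois extension cut out by $r_0$. The character $\chi$ extends to a character $\bT(E')\to\overline\Z_p^\times$ that is algebraic on the maximal compact subgroup. So $\rho_0$ is the image of a parameter of $\Res_{E'/K}\bT$ that is crystalline over $E'$. The dual of this torus is an induced $\Gal(E'/K)$-module, so the inertial type of that parameter is the trivial cocycle, up to conjugacy. Hence $\rho_0$ is potentially crystalline with inertial type $r_0|_{I_K}$. Its Hodge--Tate cocharacters are given by $\lambda$.

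Twist $\rho_0$ by an unramified character, trivial modulo the maximal ideal, composed with $\nu$. We can arrange in this way that $\phi_r$ has no eigenvalue $q_E^{\pm1}$ on $\fu_\nu$. Let $\gU_\nu$ be the unipotent group over $\cO$ defined by $\nu$. Since $H^2(\GK,\fu_\nu)=0$, we can lift $\rhobar$ step by step to a parameter $\rho$ with values in $\gU_\nu\rtimes Z_\gG(\nu)$ that projects to $\rho_0$. By Lemma \ref{lem:dR}, $\rho$ is de Rham, with the same inertial type and weights as $\rho_0$. Its monodromy operator lies in $\fu_\nu$, and it vanishes by the choice of the twist. The central character of $\rho$ restricts to $\psi$, because Tits lifts lie in $\widehat\gH^{\rm der}$.
\end{proof}

\subsection{Density}

\begin{theorem}\label{thm:dense}
Under the hypotheses of Proposition \ref{prop:lift}, the regular pinned crystalline points are Zariski dense in $\cX_\rhobar$ and in $\operatorname{Spec}R^\square_\rhobar$.
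\end{theorem}

\begin{proof}
The ring $R_\rhobar^\square$ is reduced and $\cO$-flat \cite[Theorem 1.1]{PQ}, so it suffices to treat $\cX_\rhobar$.

Suppose first that $\widehat\gH^{\rm der}$ is simply connected. By \cite[Theorems 1.2 and 1.3]{PQ} and \cite{PQT}, the irreducible components of $R^\square_\rhobar$ are normal, and they are distinguished by the restriction of the central character to $\mu$. Their rigid generic fibers are the irreducible components of $\cX_\rhobar$. Each contains a regular pinned crystalline point by Proposition \ref{prop:lift}. Theorem \ref{thm:closure} gives the result.

In general, embed $\gH$ in a group $\gH_1$ that splits over $E$, has the same derived group, and has connected center. Then $\widehat\gH_1^{\rm der}$ is simply connected, and ${}^L\gH_1\to{}^L\gH$ is surjective with kernel a torus $\mathsf Z$. Let $\rho$ be any point of $\cX_\rhobar$. The obstruction to lifting it to ${}^L\gH_1(\cO)$ lies in $H^2(\GK,\mathsf Z(\cO))$. This group is finite, since $H^2(\GK,\Lie\mathsf Z_L)=0$. After enlarging $L$, the obstruction therefore comes from the torsion of $\mathsf Z$. Tate duality gives $H^2(\GK,X_*(\mathsf Z)\otimes\Q/\Z)=0$. So $\rho$ has a lift $\rho_1$ over a larger $L$.

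The reduction $\rhobar_1$ again satisfies the hypotheses: use an invariant lift of a multiple of $\nu$, which does not change $\fu_\nu$. The map $\cX_{\rhobar_1}\to\cX_\rhobar$ preserves regular pinned crystalline points, and its image contains $\rho$. By the first case, $\rho$ lies in the closure of these points.
\end{proof}

\begin{corollary}\label{cor:ps}
The regular pinned crystalline points are Zariski dense in the character variety of ${}^L\gH$.
\end{corollary}

\begin{proof}
A point of the character variety is the pseudocharacter of a continuous parameter $\rho$ \cite[\S1]{PQ}. The compact image of $\rho$ fixes a rational point of the extended building of $\widehat\gH$. Over a larger $L$, that point is conjugate to the origin. So we may assume that $\rho$ has values in ${}^L\gH(\cO)$. Lift to $\cO$ a cocharacter $\nu$ that degenerates its reduction to a semisimple parameter $\rhobar_0$. For large $n$, the conjugate of $\rho$ by $\nu(p^{1/n})$ is integral and reduces to $\rhobar_0$. The given point is thus in the image of $\cX_{\rhobar_0}$, and Theorem \ref{thm:dense} applies.
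\end{proof}

\end{document}
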